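# Sharp stability threshold for 3D viscous non-resistive MHD internal waves near horizontal background magnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when horizontal magnetic fields suppress the Rayleigh–Taylor instability of two viscous, non-resistive, incompressible fluids in three dimensions. The fluids fill horizontally infinite layers of depths $\ell_\pm$ between no-slip walls. They meet at a free interface without surface tension and carry nonzero horizontal fields $\bar B_\pm$. We prove that the flat state is nonlinearly asymptotically stable under small frozen-in perturbations if $g(\rho_+-\rho_-)$ is below the least eigenvalue of the $2\times2$ matrix $\sum_\pm\ell_\pm^{-1}\bar B_\pm\otimes\bar B_\pm$, and nonlinearly unstable if it is above. The previous stability theorem for this system required field lines that cross the interface. We also show that stable solutions in general develop a current layer at the interface, so the $H^2$ norm of the displacement is unbounded. The proof combines a resolvent estimate in $L^1$ of the normal variable with a two-tier estimate in the horizontal frequency. It also covers a single layer with a free surface.

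## 1. Introduction

This paper is concerned with the suppression of the Rayleigh–Taylor instability by magnetic fields tangent to the interface. We first recall what linear theory predicts. A magnetic field resists only those disturbances that bend its lines, so a uniform horizontal field leaves all wave vectors perpendicular to it unstable [16, 6]. If the fields on the two sides of the interface point in different directions, every disturbance of the interface bends one of the two families of lines. This effect, magnetic shear, is a basic means of plasma confinement and is classical at the level of normal modes [19, 8]. Our aim is to prove it for the nonlinear free boundary problem.

Two fluids with constant densities $\rho_\pm>0$ and viscosities $\mu_\pm>0$ fill the slab $\mathbb R^2\times(-\ell_-,\ell_+)$. They are separated by an interface $\Sigma(t)$ that moves with the flow, and they obey

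$$
\begin{cases}
\rho_\pm(\partial_tv+v\cdot\nabla v)-\mu_\pm\Delta v+\nabla P=B\cdot\nabla B-g\rho_\pm e_3&\text{in }\Omega_\pm(t),\\
\partial_tB+v\cdot\nabla B=B\cdot\nabla v,\qquad\nabla\cdot v=\nabla\cdot B=0&\text{in }\Omega_\pm(t),\\
[v]=0,\qquad[PI-\mu\mathbb Dv]n=0,\qquad B_\pm\cdot n=0&\text{on }\Sigma(t),\\
v=0&\text{on the walls}.
\end{cases}\tag{1.1}
$$

Here $P$ is the total pressure, $g>0$, $\mathbb Dv=\nabla v+\nabla v^T$ and $[f]=f_+-f_-$. For any $\bar B_\pm\in\mathbb R^2\setminus\{0\}$, regarded as horizontal vectors, there is an equilibrium with $v=0$, $B=\bar B_\pm$ and flat interface $\Sigma=\{x_3=0\}$.

Set $J_+=(0,\ell_+)$, $J_-=(-\ell_-,0)$, $J=(-\ell_-,\ell_+)$ and $\Omega_\pm=\mathbb R^2\times J_\pm$. Write $\partial_B=\bar B_\pm\cdot\nabla$ in $\Omega_\pm$. As in Wang [23], we consider frozen-in perturbations: the initial configuration is the image of the equilibrium under a volume-preserving map $x+\eta_0$ that carries the field with it. The flow map $X=x+\eta$ then satisfies $B\circ X=\partial_BX$ at all times. Put

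$$
u=\eta_t,\quad h=\eta_3|_\Sigma,\quad\mathcal A=\operatorname{cof}\nabla X,\quad N=\mathcal Ae_3=\partial_1X\times\partial_2X,\quad\mathfrak g=g(\rho_+-\rho_-),
$$

and $\mathbb D_{\mathcal A}u=\nabla u\,\mathcal A^T+\mathcal A\nabla u^T$, where $(\nabla u)_{ij}=\partial_ju_i$. With $q=P\circ X+g\rho X_3$, system (1.1) becomes

$$
\begin{cases}
\rho u_t-\nabla\cdot(\mu\mathbb D_{\mathcal A}u\,\mathcal A)+\mathcal A\nabla q=\partial_B^2\eta,\qquad\det\nabla X=1&\text{in }\Omega_\pm,\\
[\eta]=0,\qquad([q]-\mathfrak gh)N=[\mu\mathbb D_{\mathcal A}u]N&\text{on }\Sigma,\\
\eta=0&\text{on the walls},\\
(\eta,u)|_{t=0}=(\eta_0,u_0).
\end{cases}\tag{1.2}
$$

We call the data *admissible* if they are continuous across $\Sigma$, vanish on the walls, and satisfy

$$
\det(I+\nabla\eta_0)=1,\qquad\nabla\cdot(\mathcal A_0^Tu_0)=0.\tag{1.3}
$$

All solutions below are strong: $\eta$ and $u$ are Lipschitz in $x$, the derivatives in (1.2) are locally integrable up to the boundary of each layer, and the equations hold almost everywhere.

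Let us review the earlier work. For one viscous non-resistive fluid near a uniform field, global solutions were constructed in the whole space in [17, 1], in a planar strip in [20], and in a slab with a vertical field in [21]. Cai, Han and Zhao [5] recently treated nonconstant parallel fields in two dimensions, without an interface. For free boundaries, Wang and Xin [24] obtained global solutions of inviscid resistive MHD with a transversal field, and Cai [4] treated a two-dimensional ideal plasma–vacuum problem.

The linear theory of the two-fluid problem with a single uniform field $\bar B$ is due to Wang [22], and instability for a horizontal field was studied in [14]. The result closest to ours is Wang's sharp criterion [23]: for $\mathfrak g>0$, the equilibrium is nonlinearly stable if $\bar B_3^2(\ell_+^{-1}+\ell_-^{-1})>\mathfrak g$ and unstable under the opposite inequality. The horizontal part of the field plays no role there, because stability comes from field lines anchored in the walls; see also [13]. Nonlinear inhibition by a horizontal field was proved by Jiang, Jiang and Zhao [15] in two dimensions, for a continuous density and slip walls. To our knowledge, no global stability theorem was known for (1.1) in three dimensions with fields tangent to the interface, even with the lighter fluid on top.

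To state the results, let $\hat f(\xi,x_3)$ be the Fourier transform in $x_h=(x_1,x_2)$, let $k=(1+|\xi|^2)^{1/2}$, and define

$$
|f|_j(\xi)=\sum_\pm\sum_{i=0}^jk^{j-i}\|\partial_3^i\hat f(\xi,\cdot)\|_{L^1(J_\pm)},\qquad\mathcal E_0=\sup_\xi k^5\big(|\eta_0|_2+|u_0|_2\big).
$$

In particular $\mathcal E_0\le C\sum_\pm\|(\eta_0,u_0)\|_{W^{7,1}(\Omega_\pm)}$. The threshold is

$$
\mathfrak g_c=\min_{e\in\mathbb R^2,\ |e|=1}\left(\frac{(\bar B_+\cdot e)^2}{\ell_+}+\frac{(\bar B_-\cdot e)^2}{\ell_-}\right).
$$

**Theorem 1.1.** *Let $\mathfrak g<\mathfrak g_c$. There is $\varepsilon_0>0$ such that, for all admissible data with $\mathcal E_0\le\varepsilon_0$, system (1.2) has a global solution satisfying*

$$
\|\nabla\eta\|_{L^\infty}+(1+t)^{1/2}\|\partial_B\eta\|_{L^\infty}+(1+t)\big(\|u\|_{W^{1,\infty}}+\|h\|_{W^{1,\infty}}\big)\le C\mathcal E_0,\tag{1.4}
$$

$$
\|\eta\|_{L^\infty}+\|\nabla_h\eta\|_{L^\infty}\le C\mathcal E_0(1+t)^{-1/2}\log(2+t).\tag{1.5}
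$$

*The solution is unique in a fixed ball of the space $\mathcal X$ defined in (3.3).*

**Remark 1.1.** By (1.4), $X(t)$ is a bi-Lipschitz map of the slab onto itself, so we obtain a solution of (1.1). Its velocity and interface decay like $t^{-1}$, and its magnetic perturbation like $t^{-1/2}$. No compatibility condition on the initial stress is needed.

The threshold cannot be improved.

**Theorem 1.2.** *Let $\mathfrak g>\mathfrak g_c$. There is $\varepsilon_*>0$ with the following property. There are admissible data with $\mathcal E_0$ arbitrarily small, and solutions of (1.2) with these data on finite intervals $[0,T]$, such that $\|h(T)\|_{L^\infty}\ge\varepsilon_*$.*

**Remark 1.2.** We have $\mathfrak g_c>0$ exactly when $\bar B_+$ and $\bar B_-$ are not collinear. For equal depths $\ell$ and fields of equal strength $b$ forming an angle $\varphi$,

$$
\mathfrak g_c=b^2(1-|\cos\varphi|)/\ell .
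$$

For collinear fields, Theorem 1.1 covers every stable stratification $\rho_+<\rho_-$. Instability for $\bar B_+=\bar B_-$ was already proved in [23], in other norms. We do not treat the case $\mathfrak g=\mathfrak g_c$.

The next result shows that uniform Sobolev bounds like those of [23] are false for horizontal fields. On each side of $\Sigma$ define the shear strain $\alpha=(\alpha_1,\alpha_2)$ by $\alpha_j=-|N|^{-2}\mathcal Ae_j\cdot N$.

**Theorem 1.3.** *For the solutions of Theorem 1.1, $\Gamma=[\mu\alpha]$ is independent of time. If $\Gamma\not\equiv0$, then for every $p>1$*

$$
\int_0^\infty\|\nabla u\|_{L^\infty}dt=\infty,\qquad\lim_{t\to\infty}\sum_\pm\|\partial_3^2\eta\|_{L^p(\Omega_\pm)}=\infty,\qquad\liminf_{t\to\infty}\sum_\pm\|\partial_3\partial_B\eta\|_{L^\infty(\Omega_\pm)}>0 .
$$

**Remark 1.3.** The condition $\Gamma\not\equiv0$ holds for arbitrarily small data that are smooth in each layer. For example, take $\eta_0=0$ in $\Omega_-$. In $\Omega_+$, let $x+\eta_0$ be the time-$\varepsilon$ flow of $x_3\chi(x_3)\nabla_h^\perp\phi(x_h)$, where $\chi$ is a cutoff near $0$ and $0\ne\phi\in C_c^\infty(\mathbb R^2)$. Then $\Gamma=\varepsilon\mu_+\nabla_h^\perp\phi$.

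Finally, replace the upper fluid by an atmosphere of constant total pressure. This surface wave problem is (1.2) on $\Omega_-$ alone, with $[f]=-f_-$ and $\mathfrak g=-g\rho_-$.

**Theorem 1.4.** *For every $g>0$ and every horizontal $\bar B_-\ne0$, the conclusions of Theorems 1.1 and 1.3 hold for the surface wave problem.*

The notation $A\lesssim B$ means $A\le CB$, with $C$ depending only on the physical parameters. Suprema in $\xi$ are essential suprema, and $*$ denotes convolution in $\xi$ unless stated otherwise.

Section 2 describes the difficulties and the method. Section 3 proves the stability statements, and Section 4 proves Theorems 1.2 and 1.3. Appendix A collects auxiliary inequalities, and Appendix B constructs a right inverse of the divergence.

## 2. Difficulties and outline of the proof

A transversal field gives the term $\bar B_3^2\partial_3^2\eta$, which damps all derivatives of $\eta$. A horizontal field gives only $-F^2\hat\eta$, where

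$$
F=F_\pm=\bar B_\pm\cdot\xi .
$$

This damping vanishes on a line of frequencies and weakens at large normal frequencies. Near the interface a good model is $\mu\partial_3^2\hat\eta_t=F^2\hat\eta$ with $\partial_t[\mu\partial_3\hat\eta]=0$. The strain relaxes in the bulk, while its jump on $\Sigma$ is conserved. A layer of width $(F^2t)^{-1/2}$ forms, in which $\partial_3u$ has size $1/t$. Among the $L^p$ norms of $\partial_3^2\eta$, only the $L^1$ norm stays bounded. Related layers occur in the Stokes-transport system [7].

**Step 1: Linear estimate in $L^1$ of the normal variable.** We prove a resolvent estimate in $W^{2,1}(J_\pm)$ that is uniform in $\xi$. The condition $\mathfrak g<\mathfrak g_c$ enters only through the coercivity of a quadratic form. For forcing that is integrable in time, the estimate gives a bounded $\eta$ and the decay $t^{-1}$ of $u$, $\nabla q$ and $\partial_B^2\eta$, with no loss of derivatives.

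**Step 2: Two-tier estimate of the nonlinear terms.** A general quadratic term decays only like $t^{-1}$, which is not integrable. The structure of the cofactor matrix supplies a faster factor in every term that actually occurs. Using that factor costs horizontal derivatives. We therefore let the highest horizontal derivative grow slowly while the lower ones stay bounded, in the spirit of the two-tier method of Guo and Tice [11, 12].

**Step 3: The volume constraint.** We remove the nonlinear divergence by a corrector. Its trace on $\Sigma$ has to be chosen in one way to control inertia, and in another way to control gravity and magnetic tension. An exponential filter in time reconciles the two choices.

## 3. Global in time stability

For a function $\phi$ of time with values in a Banach space, set

$$
\|\phi\|_{(t)}=\sup_{t/2\le s\le t}\|\phi(s)\|+t^{1/2}\sup_{t/2\le s<s'\le t}\frac{\|\phi(s')-\phi(s)\|}{(s'-s)^{1/2}}.\tag{3.1}
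$$

*For time-dependent functions, $|f|_j$ and the modulus $|\hat G|$ of a function on $\Sigma$ are always understood in the sense of (3.1).* Linear, product and interpolation inequalities, in particular those of Lemma A.1, carry over to (3.1) when applied to time differences.

Let $\tau=1+t$ and $\delta=1/10$, and introduce the weights

$$
\varpi=\min\{k^{-4},\tau^{\delta/4}k^{-5}\},\qquad w=\tau^{-1}\min\{\varpi,\tau^{-\delta}\},\qquad\sigma=1+|F_+|^{-2\delta}+|F_-|^{-2\delta}.
$$

They satisfy

$$
\frac\tau t\int_0^tw\,ds\lesssim\varpi,\qquad\varpi*\varpi\lesssim\varpi,\qquad\sigma*\big(k^2|\xi|^{-1}\varpi\big)\lesssim1.\tag{3.2}
$$

For the first bound, split the integral at $\tau^{\delta/4}=k$. The second holds because $k^{-4}$ is integrable and one of the two frequencies has modulus at least $|\xi|/2$. The third follows from Hölder's inequality on unit squares, since $\sigma$ is uniformly locally in $L^3$.

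Define

$$
\mathsf b=|u|_2+|u_t|_0+|\partial_B^2\eta|_0+|\nabla q|_0+\frac{|\xi|+F_+^2+F_-^2}{k}|\hat h|+\big|[\hat q]-\mathfrak g\hat h\big|,\qquad\mathsf c=k|u|_1+|u_t|_0 .
$$

Let $\mathcal X$ be the Banach space of real pairs $(\eta,q)$ with $[\eta]=0$, with $\eta=0$ on the walls, and with finite norm

$$
\|(\eta,q)\|_{\mathcal X}=\sup_{t>0,\ \xi}\left\{\frac{|\eta|_2+\tau\mathsf b}{\varpi}+\frac{\tau^{1+\delta}\mathsf c}{\sigma}+\tau^{1/4}|\nabla\cdot\eta|_1\right\}.\tag{3.3}
$$

Initial values are attained in $L^1(J)$ for almost every $\xi$.

**Proposition 3.1.** *Let $\mathfrak g<\mathfrak g_c$. There are $\varepsilon_0,\varepsilon_1>0$ such that, for admissible data with $\mathcal E_0\le\varepsilon_0$, system (1.2) has exactly one solution with $\|(\eta,q)\|_{\mathcal X}\le\varepsilon_1$. This solution satisfies $\|(\eta,q)\|_{\mathcal X}\lesssim\mathcal E_0$.*

### 3.1. Resolvent estimate

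The linear part of (1.2) is

$$
\mathcal L(\zeta,p)=\Big(\rho\zeta_{tt}-\nabla\cdot(\mu\mathbb D\zeta_t)+\nabla p-\partial_B^2\zeta,\ \ [pI-\mu\mathbb D\zeta_t]e_3-\mathfrak g\zeta_3|_\Sigma\,e_3\Big).
$$

Fix $\xi\ne0$. In this subsection functions depend only on $x_3$, a prime means $\partial_3$, $\nabla=(i\xi,\partial_3)$, and $\|\cdot\|_r$ is the $L^r$ norm. For solenoidal $\zeta$ with zero initial data, the Laplace transform $v$ of $\zeta_t$ solves a problem of the form

$$
\begin{cases}
zv-\mu\Delta v+\nabla p=f,\qquad\nabla\cdot v=0\quad\text{in }J_\pm,\qquad z=\rho\lambda+F^2/\lambda,\\
[v]=0,\qquad[pI-\mu\mathbb Dv]e_3-\mathfrak g\lambda^{-1}v_3(0)e_3=G,\qquad v(\pm\ell_\pm)=0 .
\end{cases}\tag{3.4}
$$

On $V=\{v\in H_0^1(J)^3:\nabla\cdot v=0\}$ consider the forms

$$
K=\int_J\rho|v|^2,\qquad S=\frac12\int_J\mu|\mathbb Dv|^2,\qquad W=\|Fv\|_2^2-\mathfrak g|v_3(0)|^2 .
$$

The weak form of (3.4) is $\mathfrak a_\lambda(v,\phi)=\int f\cdot\bar\phi+G\cdot\bar\phi(0)$, where $\mathfrak a_\lambda(v,v)=\lambda K+S+\lambda^{-1}W$. Set

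$$
\kappa_\pm^2=k^2+|\lambda|+F_\pm^2/|\lambda|,\qquad\bar\kappa=\max\kappa_\pm,\qquad\mathcal S=\{\lambda\ne0:|\arg\lambda|<\pi/2+\theta_0\},
$$

with $\theta_0>0$ small enough for the applications of Lemma A.2 below.

**Lemma 3.2.** *If $\mathfrak g<\mathfrak g_c$, then for $\lambda\in\mathcal S$ and $v\in V$,*

$$
|\mathfrak a_\lambda(v,v)|\gtrsim\|\kappa v\|_2^2+\|v'\|_2^2+|\lambda|^{-1}|v_3(0)|^2 .\tag{3.5}
$$

*Proof.* Integrate $v_3'=-i\xi\cdot v_h$ and $(|v_3|^2)'$ over either layer. This gives

$$
|v_3(0)|^2\le\min\{\ell_\pm|\xi|^2,\,2|\xi|\}\,\|v\|_{L^2(J_\pm)}^2 .\tag{3.6}
$$

Hence $\|Fv\|_2^2\ge\mathfrak g_c|v_3(0)|^2$, and $W$ is comparable to $\|Fv\|_2^2+|v_3(0)|^2$. The identity $\int|\mathbb Dv|^2=2\int|\nabla v|^2$ and Poincaré's inequality give $S\gtrsim\|v'\|_2^2+k^2\|v\|_2^2$. In particular $KW\lesssim S^2$. Lemma A.2 now yields $|\mathfrak a_\lambda(v,v)|\gtrsim|\lambda|K+S+|\lambda|^{-1}W$. ∎

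**Lemma 3.3.** *Let $\mathfrak g\in\mathbb R$, and suppose that (3.5) holds uniformly for $\lambda$ in an open subset of $\mathcal S$. For such $\lambda$, and for $f\in L^1(J)^3$ and $G\in\mathbb C^3$, problem (3.4) has a unique solution. It is holomorphic in $\lambda$ and satisfies*

$$
|\kappa^2v|_0+|v|_2+|\nabla p|_0+\left(\frac{\bar\kappa^2}{|\xi|}+\frac{|\xi|}{k|\lambda|}\right)|v_3(0)|\lesssim\Theta:=|f|_0+|G| .\tag{3.7}
$$

*Proof.* The Lax–Milgram lemma gives $v\in V$. Since the divergence maps $H_0^1(J)^3$ onto $L^2(J)$, there is a unique pressure $p\in L^2$. The horizontal equations, the divergence condition and the vertical equation give in turn $v_h\in W^{2,1}$, $v_3\in W^{3,1}$ and $p\in W^{1,1}$ in each layer. Each step preserves holomorphy in $\lambda$. It remains to prove (3.7).

*One layer with zero boundary values.* Suppose first that $v$ solves the first line of (3.4) in one layer and vanishes at both of its ends. This problem is uniquely solvable by the same argument. Extend $v$ by zero and combine (3.5) with $\|v\|_\infty^2\le2\|v\|_2\|v'\|_2$. We get

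$$
\kappa\|v\|_2+\|v'\|_2\lesssim\kappa^{-1/2}\|f\|_1 .\tag{3.8}
$$

Let $\omega^2=k^2+z/\mu$ with $\operatorname{Re}\omega\ge0$. Lemma A.2 gives $|\omega^2+s|\gtrsim\kappa^2$ for all $s\ge0$. Taking $s=(\operatorname{Im}\omega)^2$ and using $|\omega|\lesssim\kappa$, we find $\operatorname{Re}\omega\gtrsim\kappa$. Now $\omega^2v-v''=v+(f-\nabla p)/\mu$. After odd periodic extension, $v$ is the convolution in $x_3$ of the right side with $e^{-\omega|x_3|}/(2\omega)$. Thus

$$
\kappa^2\|v\|_1+\|v''\|_1\lesssim\|f\|_1+\|\nabla p\|_1 .\tag{3.9}
$$

To bound the pressure, extend $f$ by zero and let $p_0$ be the convolution in $x_3$ of $\nabla\cdot f$ with $-e^{-|\xi||x_3|}/(2|\xi|)$. Then $\|\nabla p_0\|_1\lesssim\|f\|_1$, and in the layer

$$
p-p_0=c_1e^{|\xi|x_3}+c_2e^{-|\xi|x_3}.
$$

The field $\Pi=\nabla(p-p_0)$ has $|\Pi|^2=2|\xi|^2(|c_1|^2e^{2|\xi|x_3}+|c_2|^2e^{-2|\xi|x_3})$. Hence $\|\Pi\|_r$ is comparable to $k^{-1/r}\|\Pi\|_\infty$ for $r=1,2$.

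Multiply the equation by $\bar\Pi$. We have $\int v\cdot\bar\Pi=0$, and $\int\Delta v\cdot\bar\Pi$ reduces to the boundary values of $v'\cdot\bar\Pi$. Therefore

$$
\|\Pi\|_1\lesssim\|f\|_1+\max_{\rm ends}|v'| .
$$

Let $J_s$ be the subinterval of length $s/\kappa$ adjacent to one end, with $s$ small. By the equation and (3.8), at that end

$$
|v'|\le\frac\kappa s\int_{J_s}|v'|+\int_{J_s}|v''|\lesssim s^{-1/2}\|f\|_1+\frac s\kappa\|\Pi\|_\infty\lesssim s^{-1/2}\|f\|_1+s\|\Pi\|_1 .
$$

Fixing $s$ small gives $\|\nabla p\|_1\lesssim\|f\|_1$, which closes (3.9).

*One layer with $v(0)=U$.* Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $|x_3|<\min\ell_\pm$. Put $\psi=x_3\chi(\kappa x_3)$ and

$$
\phi_h=U_h\psi'+\frac{i\xi}{|\xi|^2}U_3k\chi'(kx_3),\qquad\phi_3=U_3\chi(kx_3)-i(\xi\cdot U_h)\psi .
$$

Then $\nabla\cdot\phi=0$ and $\phi(0)=U$. Apply the previous step to $v-\phi$. Since $\|\nabla v\|_\infty\lesssim|v|_2$ and $\|p\|_\infty\lesssim k|\xi|^{-1}\|\nabla p\|_1$, we obtain in each layer

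$$
|\kappa^2v|_0+|v|_2+|\nabla p|_0+\|\nabla v\|_\infty+\frac{|\xi|}k\|p\|_\infty\lesssim\|f\|_1+\bar\kappa|U_h|+\frac{\bar\kappa^2}{|\xi|}|U_3| .\tag{3.10}
$$

*The trace.* Now let $v$ solve (3.4) and put $U=v(0)$. Subtract from $v$ the layerwise solution with force $f$ and trace $0$. By (3.10), the difference $\tilde v\in V$ solves (3.4) with zero force and with a datum $\tilde G$ such that

$$
|\tilde G_h|+|\xi|k^{-1}|\tilde G_3|\lesssim\Theta .
$$

Use (3.5), and apply (3.6) and the trace inequality in the layer where $\kappa=\bar\kappa$. This gives

$$
\bar\kappa|U_h|^2+\left(\frac{\bar\kappa^2k}{|\xi|^2}+\frac1{|\lambda|}\right)|U_3|^2\lesssim|\mathfrak a_\lambda(\tilde v,\tilde v)|\lesssim\Theta\left(|U_h|+\frac k{|\xi|}|U_3|\right).\tag{3.11}
$$

As $\bar\kappa\ge k$, the left side dominates $\bar\kappa(|U_h|+k|U_3|/|\xi|)^2$. Hence $\bar\kappa|U_h|\lesssim\Theta$.

Next subtract instead the layerwise solution with force $f$ and trace $(U_h,0)$. By (3.10) and the bound just proved, the new $\tilde G$ obeys the same estimate. So (3.11) holds with $U_h$ replaced by $0$ on both sides. This is the bound for $v_3(0)$ in (3.7), and (3.10) gives the rest. ∎

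### 3.2. Decay in time estimate for the linear system

In the rest of Section 3 we assume $\mathfrak g<\mathfrak g_c$.

**Lemma 3.4.** *Let $|f|_0+|\hat G|\le w$. Let $\zeta_0,\zeta_1$ be solenoidal, continuous across $\Sigma$ and zero on the walls, with $|\zeta_0|_2+|\zeta_1|_2\le k^{-5}$. Then*

$$
\mathcal L(\zeta,p)=(f,G),\qquad\nabla\cdot\zeta=0,\qquad(\zeta,\zeta_t)|_{t=0}=(\zeta_0,\zeta_1)
$$

*has a unique solution in $\mathcal X$, and $\|(\zeta,p)\|_{\mathcal X}\lesssim1$.*

*Proof.* Subtracting $e^{-t}(\zeta_0+t(\zeta_0+\zeta_1))$ reduces the problem to zero initial data. The Laplace transform then gives (3.4), and hence uniqueness.

By (3.7), each entry of $\mathsf b$ is obtained from $(f,G)$ by a holomorphic multiplier bounded on $\mathcal S$, uniformly in $\xi$. For the last entry we also use

$$
[p]-\mathfrak g\lambda^{-1}v_3(0)=G_3+2[\mu v_3'] .
$$

Lemma A.3 therefore defines a solution. Together with (3.2), it gives

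$$
\mathsf b\lesssim w+\frac1t\int_0^tw\lesssim\tau^{-1}\varpi,\qquad|\zeta|_2\lesssim\int_0^tw+t\,|\zeta_t|_2\lesssim\varpi .
$$

The transforms of $\zeta,\zeta_t,\zeta_{tt}$ are $v/\lambda$, $v$, $\lambda v$, so the initial values vanish.

Finally, in each layer (3.7) and interpolation give

$$
k|v|_1+|\lambda||v|_0\lesssim\Big(\frac k\kappa+\frac{|\lambda|}{\kappa^2}\Big)\Theta\lesssim\min\{1,\,k\sigma|\lambda|^\delta\}\,\Theta,
$$

because $k/\kappa\le\min\{1,k|\lambda|^{1/2}/|F|\}$. For $t\ge1$, Lemma A.3 then yields

$$
\mathsf c\lesssim w+k\sigma t^{-1-\delta}\varpi\lesssim\sigma\tau^{-1-\delta}.
$$

For $t\le1$ we use $\mathsf c\lesssim\mathsf b$. ∎

### 3.3. Estimate of the nonlinear terms

System (1.2) is equivalent to

$$
\mathcal L(\eta,q)=(f,G),\qquad\nabla\cdot\eta=D,\tag{3.12}
$$

where, with $E=\mu(\mathbb D_{\mathcal A}u\,\mathcal A-\mathbb Du)$,

$$
f=\nabla\cdot E-(\mathcal A-I)\nabla q,\qquad G=[Ee_3]-([q]-\mathfrak gh)(N-e_3),\qquad D=\nabla\cdot\eta+1-\det\nabla X .
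$$

We need two identities, valid for every element of $\mathcal X$. Let $\partial$ be $\partial_t$, $\bar B_+\cdot\nabla$ or $\bar B_-\cdot\nabla$. Piola's identity gives

$$
\partial D=\nabla\cdot R^\partial,\qquad R^\partial=(I-\mathcal A)^T\partial\eta .\tag{3.13}
$$

The component $R_3^\partial=(e_3-N)\cdot\partial\eta$ is continuous across $\Sigma$ and vanishes on the walls. We write $R^t$ and $R^B$ for the fields corresponding to $\partial_t$ and $\partial_B$.

On $\Sigma$ let $\mathcal C=\operatorname{cof}\nabla_hX_h$. Then $N_h=-\mathcal C\nabla_hh$ and $\partial N_3=\nabla_h\cdot(\mathcal C^T\partial\eta_h)$. Hence

$$
\partial\big(h(1-N_3)\big)-R_3^\partial=-\nabla_h\cdot H^\partial,\qquad H^\partial=h\,\mathcal C^T\partial\eta_h .\tag{3.14}
$$

Set $m_0=\mathbf 1_{|\xi|\le1}\,\widehat{h(1-N_3)}$ and $r_\pm=R_3^{\bar B_\pm\cdot\nabla}|_\Sigma$.

We first record the decay of the individual factors.

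**Lemma 3.5.** *If $\|(\eta,q)\|_{\mathcal X}\le1$, then*

$$
|\eta|_2+\tau^{1/2}|\partial_B\eta|_1+\tau\mathsf b\lesssim\varpi,\tag{3.15}
$$

$$
k|\eta|_1+|\eta_3|_2+\tau^{1/2}\big(k|\partial_B\eta|_0+|\partial_B\eta_3|_1\big)+\tau\big(k|u|_1+|u_t|_0\big)\lesssim\tau^{-\delta}\sigma,\tag{3.16}
$$

$$
\int k|\eta|_1\,d\xi\lesssim\tau^{-1/2}\log(1+\tau),\qquad|\partial_B^2\eta_3|_1\lesssim\tau^{-5/8}.\tag{3.17}
$$

*Proof.* We work in one layer and put $\vartheta=\min\{1,\tau^{-1/2}|F|^{-1}\}$, so that $\vartheta^{1/2}\le\tau^{-\delta}\sigma$. Interpolation gives $|F||\eta|_1\lesssim|\partial_B^2\eta|_0^{1/2}|\eta|_2^{1/2}$. This proves (3.15) and $|\eta|_1\lesssim\vartheta\varpi$. The latter bound implies the first part of (3.17).

Next,

$$
|\eta_3|_2\lesssim k|\eta|_1+|\nabla\cdot\eta|_1\lesssim\vartheta+\tau^{-1/4},
$$

$$
k|\partial_B\eta|_0+|\partial_B\eta_3|_1\lesssim|\partial_B^2\eta|_0^{1/2}\big(k|\eta|_1+|\eta_3|_2\big)^{1/2}\lesssim(\tau^{-1}\varpi)^{1/2}(\vartheta+\tau^{-1/4})^{1/2}.
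$$

Since $\delta<1/8$, this proves (3.16). Multiplying the last line by $|F|$ and using $F^2(\vartheta+\tau^{-1/4})\lesssim k^2\tau^{-1/4}$ gives the second part of (3.17). ∎

**Lemma 3.6.** *Let $\|(\eta,q)\|_{\mathcal X}\le\varepsilon\le1$. Then $|D|_1\lesssim\varepsilon^2\tau^{-1/4}$ and $\mathcal Q\lesssim\varepsilon^2w$, where*

$$
\begin{aligned}
\mathcal Q={}&|f|_0+|\hat G|+|D_t|_1+|R^t|_0+|\partial_tR^t|_0+|\partial_BR^B|_0\\
&+|m_0|+\mathbf 1_{|\xi|\le1}\sum_\partial|\hat H^\partial|+\mathbf 1_{|\xi|>1}\sum_\pm\frac{|F_\pm|}{|\xi|}|\hat r_\pm| .
\end{aligned}
$$

*For two such pairs at distance $d$ in $\mathcal X$, the differences of these terms obey the same bounds with $\varepsilon d$ in place of $\varepsilon^2$.*

*Proof.* Every term is a sum of multilinear expressions of degree two to five, and we estimate each factor separately. It therefore suffices to prove the bounds with $\varepsilon=1$.

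Call the quantities in (3.16) *fast*. Lemma A.1 bounds each monomial by a convolution. Suppose its factors obey (3.15) and their time rates multiply to $\tau^{-1}$ or better. Then the convolution is $O(\tau^{-1}\varpi)$ by (3.2). If one factor is fast, it is also $O(\tau^{-1-\delta})$. This second bound survives an extra weight $k$ or $k/|\xi|$ on one other factor. The two bounds together give $O(w)$.

*Viscous terms.* Each monomial of $E$ has one factor $\nabla u$, and its other factors are $\nabla\eta$. In $k|E|_0$ we measure in $L^1$ the factor on which the weight $k$ falls. That factor is bounded by $k|\eta|_1$ or $k|u|_1$, so it is fast.

The polynomials $Ee_3$ and $D_t=(I-\mathcal A):\nabla u$ vanish when $\nabla_h\eta=\nabla_hu=0$. So each of their monomials contains a horizontal derivative, which is fast in $|\cdot|_1$. Thus

$$
|\nabla\cdot E|_0+|[\widehat{Ee_3}]|+|D_t|_1\lesssim k|E|_0+|Ee_3|_1+|D_t|_1\lesssim w .
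$$

Each monomial of $D$ also contains a factor $\nabla_h\eta$, so (3.17) gives $|D|_1\lesssim\tau^{-1/4}$.

*Pressure terms.* Each monomial of $N-e_3$ contains the fast factor $\nabla_h\eta$. This settles the rest of $G$ and the term $(N-e_3)\partial_3q$. The remaining pressure terms contain $\nabla\eta\,\nabla_hq$. The estimate by $|\nabla\eta|_1*|\nabla q|_0$ gives $\tau^{-1}\varpi$. The estimate by $|\nabla\eta|_0*|\nabla_hq|_1$ gives $\tau^{-1-\delta}$, since $|\nabla_hq|_1\lesssim k|\nabla q|_0$.

*The fields $R^t$ and $R^B$.* Every monomial of $R^t$ and $\partial_tR^t$ contains $u$ or $u_t$, and both are fast.

In $\partial_BR^B$ we measure the twice differentiated factor in $|\cdot|_0$ and the others in $|\cdot|_1$. By (3.15) this gives $\tau^{-1}\varpi$. If a monomial of $R^B$ has a factor $\nabla_h\eta$ coming from $\mathcal A$, then this factor is fast, whether or not $\partial_B$ falls on it. The only other monomials of $R^B$ are $\partial_B\eta_j\,\partial_3\eta_3$ and $\partial_B\eta_3\,\partial_3\eta_j$ with $j=1,2$. Their derivatives produce

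$$
\partial_B^2\eta_j\,\partial_3\eta_3,\qquad\partial_B\eta_j\,\partial_B\partial_3\eta_3,\qquad\partial_B\eta_3\,\partial_B\partial_3\eta_j,\qquad\partial_B^2\eta_3\,\partial_3\eta_j .
$$

In the first three, the factor containing $\eta_3$ is fast. By (3.17), the last one is at most

$$
C\,|\partial_B^2\eta_3|_1*|\eta|_1\lesssim\tau^{-9/8}\log(1+\tau)\lesssim\tau^{-1-\delta}.
$$

*Interface terms for $|\xi|\le1$.* Here $w$ is comparable to $\tau^{-1-\delta}$. Every monomial of $m_0$ or $H^\partial$ contains $h$ and a fast factor $\nabla_h\eta$ or $u$. It suffices to use $|\hat h|\lesssim\tau^{-1}k|\xi|^{-1}\varpi$.

*Interface terms for $|\xi|>1$.* Fix the sign and drop it. Since $N\cdot\partial_BX=0$, we have $r=\bar B\cdot(I-\mathcal C)\nabla_hh$. This is a combination of the Jacobians $\partial_1h\,\partial_2\eta_j-\partial_2h\,\partial_1\eta_j$. With $\xi''=\xi-\xi'$,

$$
|\hat r(\xi)|\lesssim\int|\xi'\wedge\xi''|\,|\hat h(\xi')|\,|\eta|_1(\xi'')\,d\xi' .
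$$

Hence $|\hat r|\lesssim(\tau^{-1}k\varpi)*(k|\eta|_1)\lesssim\tau^{-1-\delta}$. The region $|\xi'|\le2|\xi''|$ contributes $O(\tau^{-1}\varpi)$, because there $|\xi''|\ge|\xi|/3$, and $k\varpi$ is integrable.

In the remaining region $|\xi'|$ is comparable to $|\xi|>1$. Write $F'=\bar B\cdot\xi'$ and $F''=\bar B\cdot\xi''$. Then $|\xi'\wedge\xi''|\lesssim|F'||\xi''|+|\xi'||F''|$, so

$$
\frac{|F|}{|\xi|}|\xi'\wedge\xi''|\lesssim\frac{F'^2}{|\xi'|}|\xi''|+|F'||F''|+|\xi''|^2 .
$$

The three terms contribute at most constant multiples of

$$
\mathsf b*|\eta|_2,\qquad|\partial_B\eta|_1*|\partial_B\eta|_1,\qquad\tau^{-1}\varpi\int k|\eta|_2\,d\xi .
$$

Each is $O(\tau^{-1}\varpi)$. ∎

### 3.4. Correction of the volume constraint

We use the following one-dimensional analogue of Bogovskii's operator [3]. It is constructed in Appendix B.

**Lemma 3.7.** *For each $\xi\ne0$ there is a linear map $(d,m)\mapsto\psi=\mathcal B(d,m)$ such that $\nabla\cdot\psi=d$ in $J_\pm$, $\psi(0^\pm)=me_3$, and $\psi=0$ on the walls. If $d=\nabla\cdot R$ with $R_3\in W^{1,1}(J)$ vanishing on the walls, then*

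$$
|\psi|_0\lesssim|R|_0+\frac{|m-R_3(0)|}{|\xi|},\qquad
|\psi|_2\lesssim|d|_1+\begin{cases}k|m|,&|\xi|>1,\\|R|_0+|\xi|^{-1}|m-R_3(0)|,&|\xi|\le1 .\end{cases}
$$

In this subsection we identify functions with their horizontal Fourier transforms. Put

$$
m_*(d)=\int_{J_-}e^{|\xi|x_3}d\,dx_3,\qquad\mathcal B_*d=\mathcal B(d,m_*(d)).
$$

Then $|m_*(d)|\le|d|_0$. For $d=\nabla\cdot R$, integration by parts gives $|m_*(d)-R_3(0)|\lesssim|\xi||R|_0$. Hence

$$
|\mathcal B_*d|_0\lesssim|R|_0,\qquad|\mathcal B_*d|_2\lesssim|d|_1+|R|_0,\qquad|\mathcal B(0,m)|_2\lesssim\frac{k^2}{|\xi|}|m| .\tag{3.18}
$$

Let $\mathcal J\phi(t)=\int_0^te^{s-t}\phi(s)\,ds$. The corrector associated with $\eta$ is

$$
\Psi=\mathcal B(D,m),\qquad m=m_0-\mathcal J\nu_t,\qquad\nu=m_0-m_*(D).
$$

**Lemma 3.8.** *Let $\|(\eta,q)\|_{\mathcal X}\le\varepsilon\le1$, with admissible initial values satisfying $\mathcal E_0\le\varepsilon$. Then $\|(\Psi,0)\|_{\mathcal X}\lesssim\varepsilon^2$, and $(\tilde f,\tilde G)=\mathcal L(\Psi,0)$ satisfies $|\tilde f|_0+|\tilde G|\lesssim\varepsilon^2w$. For two pairs with the same initial values, the difference bounds of Lemma 3.6 hold here too.*

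*The values $\Psi(0)$ and $\Psi_t(0)$ depend only on the data and are $O(\mathcal E_0^2k^{-5})$ in $|\cdot|_2$. The fields $\eta_0-\Psi(0)$ and $u_0-\Psi_t(0)$ are solenoidal.*

*Proof.* For $|\xi|>1$ we have $k|\nu_t|\le|D_t|_1$. For $|\xi|\le1$, identity (3.14) gives $|\nu_t|\lesssim|\xi|(|H^t|+|R^t|_0)$. By Lemmas 3.6 and A.3,

$$
k^2|\xi|^{-1}\big(|\nu_t|+|\mathcal J\nu_t|\big)+k|m|\lesssim\varepsilon^2w .\tag{3.19}
$$

Since $m_t=m_*(D_t)+\mathcal J\nu_t$, we have

$$
\Psi_t=\mathcal B_*D_t+\mathcal B(0,\mathcal J\nu_t),\qquad\Psi_{tt}=\partial_t\mathcal B_*D_t+\mathcal B(0,\nu_t-\mathcal J\nu_t).
$$

The first bound in (3.18), applied to difference quotients, gives $|\partial_t\mathcal B_*D_t|_0\lesssim|\partial_tR^t|_0$. Thus $|\Psi_t|_2+|\Psi_{tt}|_0\lesssim\varepsilon^2w$.

In each layer,

$$
\partial_B^2\Psi=\mathcal B(\nabla\cdot\partial_BR^B,\ \partial_B^2m_0)+F^2\mathcal B(0,\mathcal J\nu_t).
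$$

Lemma 3.7 holds in each layer separately, so the first term has $|\cdot|_0$ norm at most

$$
C|\partial_BR^B|_0+C\frac{|F|}{|\xi|}\big|\partial_Bm_0-R_3^B(0)\big|\lesssim\mathcal Q .
$$

Here we used (3.14) for $|\xi|\le1$, and $m_0=0$ for $|\xi|>1$. With (3.19), this gives $|\partial_B^2\Psi|_0\lesssim\varepsilon^2w$. The terms of $\mathsf b$ and of $\mathcal L$ that contain $\Psi_3|_\Sigma=m$ are bounded by (3.19).

At $t=0$ we have $\Psi(0)=\mathcal B(D(0),m_0(0))$ and $\Psi_t(0)=\mathcal B_*\nabla\cdot R^t(0)$. By (1.3), their divergences are $\nabla\cdot\eta_0$ and $\nabla\cdot u_0$. The bound for $\Psi_t(0)$ follows from (3.18).

For $\Psi(0)$, apply (3.13) and (3.14) to the path $s\eta_0$, $0\le s\le1$, with $\partial=\partial_s$, and integrate in $s$. This gives $D(0)=\nabla\cdot R$ and, for $|\xi|\le1$, $m_0(0)-R_3(0)=-i\xi\cdot H$. Here $R$ and $H$ are polynomials in $(\eta_0,\nabla\eta_0)$ with no constant or linear terms. Lemma 3.7 yields $|\Psi(0)|_2\lesssim\mathcal E_0^2k^{-5}$.

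Finally, integrating $\Psi_t$ gives $|\Psi|_2\lesssim\varepsilon^2\varpi$, and $\nabla\cdot\Psi=D$ is bounded by Lemma 3.6. The construction is linear in $(D,m_0)$, so the difference bounds follow in the same way. ∎

### 3.5. Global existence

*Proof of Proposition 3.1.* Consider the closed subset of the $\varepsilon_1$-ball of $\mathcal X$ formed by the pairs with initial values $(\eta_0,u_0)$. For small $\varepsilon_0$ it contains $(e^{-t}(\eta_0+t(\eta_0+u_0)),0)$.

Given $(\eta,q)$ in this set, let $(\zeta,p)$ be the solution from Lemma 3.4 with right side $(f,G)-\mathcal L(\Psi,0)$ and initial values $(\eta_0-\Psi(0),u_0-\Psi_t(0))$. Define

$$
\mathcal T(\eta,q)=(\Psi+\zeta,p).
$$

By Lemmas 3.4, 3.6 and 3.8, on the ball of any radius $\varepsilon\in[\mathcal E_0,\varepsilon_1]$ we have $\|\mathcal T(\eta,q)\|_{\mathcal X}\le C(\mathcal E_0+\varepsilon^2)$, and $\mathcal T$ has Lipschitz constant at most $C\varepsilon$. Choose $\varepsilon_1$ small and then $\varepsilon_0$ small. Then $\mathcal T$ has a unique fixed point, and its norm is $O(\mathcal E_0)$.

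A fixed point solves (3.12). Conversely, by the uniqueness in Lemma 3.4, every solution in the ball is a fixed point. ∎

*Proof of Theorem 1.1.* We have $\|f\|_{L^\infty}\lesssim\int|f|_1\,d\xi$ and $k|\hat h|\lesssim\mathcal E_0\tau^{-1}k^2|\xi|^{-1}\varpi$. So (1.4) and (1.5) follow from Proposition 3.1, (3.15) and (3.17).

Fourier inversion also shows that $\nabla\eta$, $\nabla u$, $\nabla\partial_B\eta$ and $q$ are continuous on each closed layer. It shows as well that $\nabla^2\eta$, $\nabla^2u$, $u_t$ and $\nabla q$ are bounded in $L^\infty_{x_h}L^1_{x_3}$. Thus the solution is strong. ∎

*Proof of Theorem 1.4.* Delete all quantities with index $+$, and take

$$
V=\{v\in H^1(J_-)^3:\ v(-\ell_-)=0,\ \nabla\cdot v=0\}.
$$

Since $\mathfrak g<0$, the form $W$ is comparable to $\|Fv\|_2^2+|v_3(0)|^2$. Korn's inequality $\|v\|_{H^1(\Omega_-)}\lesssim\|\mathbb Dv\|_{L^2(\Omega_-)}$ holds for fields vanishing on the bottom [2, Lemma 2.7]. By localization in $\xi$, it gives $S\gtrsim\|v'\|_2^2+k^2\|v\|_2^2$. Hence (3.5) holds. No other step in Section 3 or Section 4.2 requires the upper layer. ∎

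## 4. Sharpness of the stability result

### 4.1. Instability above the threshold

Let $\mathfrak g>\mathfrak g_c$. We find growing modes variationally, as in [10, 23], and then apply the bootstrap argument of Guo and Strauss [9] to the time-one map.

**Lemma 4.1.** *There is $\Lambda>0$ with the following properties.*

*(i) There is a bounded set $\mathcal O=-\mathcal O$ of positive measure such that, for $\xi\in\mathcal O$, the homogeneous linear system has a solution $e^{\lambda(\xi)t}\phi_\xi$ with*

$$
\tfrac34\Lambda\le\lambda(\xi)=\lambda(-\xi)\le\Lambda,\qquad\phi_{\xi,3}(0)=1,\qquad|\phi_\xi|_2\lesssim1,\qquad\phi_{-\xi}=\bar\phi_\xi .
$$

*(ii) Let $\beta=\frac54\Lambda$. If $\theta_0$ is small, (3.5) holds for $\lambda\in\beta+\mathcal S$ and almost every $\xi$.*

*Proof.* For $\lambda>0$ let

$$
\Phi(\lambda,\xi)=\min\{\lambda^2K+\lambda S+\|Fv\|_2^2:\ v\in V,\ v_3(0)=1\}.
$$

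This function is continuous and strictly increasing in $\lambda$, and $\Phi\gtrsim\lambda$ uniformly in $\xi$. Take $v_h=i\xi v_3'/|\xi|^2$, with $v_3$ a smooth approximation of the piecewise linear function equal to $1$ at $0$ and to $0$ on the walls. We get

$$
\Phi(0+,\xi)\le\sum_\pm F_\pm^2\left(\frac1{\ell_\pm|\xi|^2}+\frac{\ell_\pm}3\right).
$$

The right side is below $\mathfrak g$ on a nonempty open set of small $\xi$.

Where $\Phi(0+,\xi)<\mathfrak g$, define $\lambda(\xi)$ by $\Phi(\lambda(\xi),\xi)=\mathfrak g$, and elsewhere put $\lambda(\xi)=0$. Then $\Lambda=\operatorname{ess\,sup}\lambda(\xi)\in(0,\infty)$. The unique minimizer $\phi_\xi$ is measurable in $\xi$, and its Euler–Lagrange equation is $\mathfrak a_{\lambda(\xi)}(\phi_\xi,\cdot)=0$. Restricting $\xi$ to a suitable subset proves (i).

By the definition of $\Lambda$, we have $\Lambda^2K+\Lambda S+W\ge0$ on $V$. So $W_\beta=\beta^2K+\beta S+W$ is comparable to $S$. For $\lambda=\beta+\lambda'$ with $\lambda'\in\mathcal S$, Lemma A.2 gives

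$$
|\lambda\mathfrak a_\lambda(v,v)|=|\lambda'^2K+\lambda'(S+2\beta K)+W_\beta|\gtrsim|\lambda'|^2K+(1+|\lambda'|)S .
$$

Since $|\lambda|$ is comparable to $1+|\lambda'|$, we obtain $|\mathfrak a_\lambda(v,v)|\gtrsim|\lambda|K+S$. This implies (3.5), because $|\lambda|\gtrsim1$. ∎

For $Y=(\eta,u)$ at a fixed time, put $\|Y\|_*=\int(|\eta|_2+|u|_2)\,d\xi$. Let $L$ be the time-one map of the linear system on solenoidal pairs. Repeat the proof of Lemma 3.4 after multiplying by $e^{-\beta t}$, using Lemmas 3.3 and 4.1(ii). This gives

$$
\|L^jy\|_*\lesssim e^{\beta j}\|y\|_* .\tag{4.1}
$$

For admissible $Y$, let $\mathcal PY=Y-(\Psi(0),\Psi_t(0))$ be the solenoidal pair from Lemma 3.8.

**Lemma 4.2.** *If $Y$ is admissible and $\|Y\|_*$ is small, then (1.2) has a solution on $[0,1]$ with data $Y$. Its value $TY$ at $t=1$ is admissible, and*

$$
\|Y-\mathcal PY\|_*+\|TY-L\mathcal PY\|_*\lesssim\|Y\|_*^2 .
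$$

*Proof.* Let $\mathsf n(\xi)=\sup_{t\le1}(|\eta|_2+\mathsf b)$. Extend the forcing beyond $t=1$ by its value at $t=1$, which does not affect the solution on $[0,1]$. The argument for (4.1) shows that the linear solution satisfies, pointwise in $\xi$,

$$
\mathsf n\lesssim|\zeta_0|_2+|\zeta_1|_2+\sup_{t\le1}\big(|f|_0+|\hat G|\big).
$$

By Lemma A.1 and $k|\hat h|\lesssim|\eta|_2$, the quantity $\mathcal Q$ is bounded on $(0,1]$ by the sum of the convolution powers $\mathsf n^{*2},\dots,\mathsf n^{*5}$. The proof of Lemma 3.8 gives the same bound for the corrector and its initial values.

By Young's inequality, the map $\mathcal T$ of Section 3.5 is a contraction on a small ball for the norm $\int\mathsf n\,d\xi$. Its fixed point differs from the linear solution with data $\mathcal PY$ by $O(\|Y\|_*^2)$. The value at $t=1$ is admissible because $\det\nabla X=1$ on $[0,1]$. ∎

*Proof of Theorem 1.2.* Let $\hat y=\mathbf 1_{\mathcal O}(\phi_\xi,\lambda(\xi)\phi_\xi)$ and $A_j=\int_{\mathcal O}e^{\lambda(\xi)j}d\xi$. Then

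$$
\|L^jy\|_*\le C_1A_j,\qquad A_i\le e^{-\frac34\Lambda(j-i)}A_j\quad(i\le j).
$$

The interface height of $L^jy$ at $x_h=0$ is a fixed positive multiple of $A_j$.

For small $\varepsilon$, solve

$$
Y_0=(\eta_0,u_0)=\varepsilon y+\Big(\mathcal B_*D(\eta_0),\ \mathcal B_*\nabla\cdot\big((I-\mathcal A_0)^Tu_0\big)\Big)
$$

by contraction in the norm $\mathcal E_0$. This is possible by (3.18) and the representation $D(\eta_0)=\nabla\cdot R$ from the proof of Lemma 3.8. Then $Y_0$ is admissible, $\mathcal E_0\lesssim\varepsilon$, and $\|Y_0-\varepsilon y\|_*\lesssim\varepsilon^2$.

Put $Y_{j+1}=TY_j$. Lemma 4.2 and (4.1) give

$$
\|Y_j-\varepsilon L^jy\|_*\lesssim\varepsilon^2e^{\beta j}+\sum_{i<j}e^{\beta(j-i)}\|Y_i\|_*^2 .
$$

Suppose that $\|Y_i\|_*\le2C_1\varepsilon A_i$ for $i<j$. Since $\beta<\frac32\Lambda$, the left side is then at most $C_2(\varepsilon A_j)^2$, with $C_2$ independent of $j$. So the induction continues as long as $\varepsilon A_j\le\varepsilon_2$, where $\varepsilon_2>0$ is small and fixed.

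For a large integer $n$ take $\varepsilon=\varepsilon_2/A_n$. Then $h(n,0)\ge c\varepsilon_2-C\varepsilon_2^2=:\varepsilon_*>0$, while $\varepsilon\to0$ as $n\to\infty$. ∎

### 4.2. Concentration at the interface

*Proof of Theorem 1.3.* Since $\mathcal A=(\nabla X)^{-T}$, we have $\partial_t(\mathcal A^T\mathcal A)=-\mathcal A^T\,\mathbb D_{\mathcal A}u\,\mathcal A$. Therefore

$$
\partial_t\alpha_j=|N|^{-2}(\mathcal Ae_j+\alpha_jN)\cdot\mathbb D_{\mathcal A}u\,N .
$$

The vectors $\mathcal Ae_j+\alpha_jN$, $j=1,2$, are orthogonal to $N$ and form the basis dual to $\partial_1X,\partial_2X$. So they agree on the two sides of $\Sigma$. By (1.2), $[\mu\mathbb D_{\mathcal A}u]N$ is parallel to $N$, and hence $\partial_t[\mu\alpha]=0$.

When $\nabla_h\eta=0$ we have $\alpha=\partial_3\eta_h$. Thus (1.4), (1.5) and (3.17) imply, as $t\to\infty$,

$$
[\mu\partial_3\eta_h]\to\Gamma\ \text{ uniformly},\qquad\sup_{x_h}\|\partial_3\eta(t,x_h,\cdot)\|_{L^1(J)}\to0 .\tag{4.2}
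$$

Assume $\Gamma\not\equiv0$. If $\|\nabla u\|_{L^\infty}$ were integrable in time, $\nabla\eta$ would converge uniformly on each closed layer. Its limit would be zero by (1.5), which contradicts (4.2).

Next, choose an open set of $x_h$ on which $|\Gamma|\ge c>0$. For $\phi=\partial_3\eta(t,x_h,\cdot)$ and small $s$,

$$
|\phi(0^\pm)|\le s^{-1}\|\phi\|_{L^1(J_\pm)}+s^{1-1/p}\|\phi'\|_{L^p(J_\pm)} .
$$

By (4.2), for large $t$ we have $\sum_\pm\|\phi'\|_{L^p(J_\pm)}\gtrsim c\,s^{1/p-1}$ uniformly on this set. Since $s$ is arbitrary, the second assertion follows.

Finally, suppose that $\partial_3\partial_B\eta\to0$ uniformly in both layers along a sequence of times. Then (4.2) gives $(\bar B_+\cdot\nabla)(\bar B_-\cdot\nabla)\Gamma=0$ in the sense of distributions. The traces of $\nabla\eta_0$ lie in $L^2\cap L^\infty$, so $\Gamma\in L^2(\mathbb R^2)$. Its Fourier transform is supported on two lines, so $\Gamma=0$, a contradiction. ∎

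## Appendix A. Auxiliary inequalities

**Lemma A.1.** *In each layer,*

$$
\|\hat f(\xi,\cdot)\|_{L^\infty}\lesssim|f|_1\lesssim|f|_0^{1/2}|f|_2^{1/2},\qquad|fg|_0\lesssim|f|_0*|g|_1,\qquad|fg|_1\lesssim|f|_1*|g|_1,
$$

$$
k|fg|_0\lesssim(k|f|_0)*|g|_1+|f|_1*(k|g|_0).
$$

*Proof.* On a bounded interval, $\|\phi\|_\infty\lesssim\|\phi\|_1+\|\phi'\|_1$ and $\|\phi'\|_1^2\lesssim\|\phi\|_1(\|\phi\|_1+\|\phi''\|_1)$. These give the first chain. The product bounds follow from Leibniz's rule, Minkowski's inequality and $k(\xi)\le k(\xi')+k(\xi-\xi')$. ∎

**Lemma A.2.** *Given $C_0$, there are $c,\theta_0>0$ such that*

$$
|ae^{i\theta}+be^{-i\theta}+s|\ge c(a+b+s)
$$

*whenever $a,b,s\ge0$, $ab\le C_0s^2$ and $|\theta|\le\pi/2+\theta_0$.*

*Proof.* Call the left side $Z$. For $|\theta|\le\pi/4$, take the real part. Otherwise, with $\theta_0<\pi/4$, the imaginary part gives $|a-b|\le\sqrt2Z$. Hence $a+b\le\sqrt2Z+2\sqrt{C_0}\,s$. The real part gives $s\le Z+\theta_0(a+b)$. For small $\theta_0$, these two inequalities prove the claim. ∎

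The next lemma is a weighted form of Hölder maximal regularity; compare [18, Chapter 4].

**Lemma A.3.** *Let $M(\lambda)$ be a holomorphic family of operators between Banach spaces, with $\|M(\lambda)\|\le1$ on $\mathcal S$. Let $\|\phi\|_{(t)}\le w(t)$, where $w$ is a constant or the weight of Section 3 at a fixed $\xi$. Then there is a function $M(\partial_t)\phi$ whose Laplace transform is $M(\lambda)$ applied to that of $\phi$. It depends only on past values of $\phi$, and*

$$
\|M(\partial_t)\phi\|_{(t)}\lesssim w(t)+\frac1t\int_0^tw,\qquad\Big\|\int_0^tM(\partial_t)\phi\Big\|\lesssim\int_0^tw .
$$

*If also $\|M(\lambda)\|\le A|\lambda|^\delta$, the term $t^{-1}\int_0^tw$ may be multiplied by $At^{-\delta}$. Moreover $\|\mathcal J\phi\|_{(t)}\lesssim w(t)$.*

*Proof.* Let $\mathcal K(t)=\frac1{2\pi i}\int e^{\lambda t}M(\lambda)\lambda^{-1}d\lambda$. The contour consists of an arc of radius $1/t$ and the rays $\arg\lambda=\pm(\pi+\theta_0)/2$. For $j\le2$ we have $\|\mathcal K^{(j)}(t)\|\lesssim t^{-j}$, and under the extra hypothesis also $\|\mathcal K^{(j)}(t)\|\lesssim At^{-j-\delta}$. Define

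$$
M(\partial_t)\phi=\partial_t\int_0^t\mathcal K(t-r)\phi(r)\,dr .
$$

The bound for the time integral is immediate.

Fix $t$ and use a smooth cutoff to write $\phi=\phi_1+\phi_2$, with $\phi_1$ supported in $[0,t/4]$ and $\phi_2=0$ on $(-\infty,t/8]$. For $s\in[t/2,t]$, the contribution of $\phi_1$ is $\int\mathcal K'(s-r)\phi_1(r)\,dr$. This function and $t$ times its derivative are $O(t^{-1}\int_0^tw)$. Under the extra hypothesis they gain the factor $At^{-\delta}$.

On $(-\infty,t]$, the function $\phi_2$ has $C^{1/2}$ seminorm $H\lesssim t^{-1/2}w(t)$. By integration by parts and mollification, its contribution is

$$
\mathcal K(t)\phi_2(s)+\int_0^t\mathcal K'(r)\big(\phi_2(s-r)-\phi_2(s)\big)\,dr=O(Ht^{1/2}).
$$

Compare the values at $s$ and $s'=s+d$. The first term and the range $r<d$ contribute $O(Hd^{1/2})$. The range $r>d$ contributes

$$
-\big(\mathcal K(t)-\mathcal K(d)\big)\big(\phi_2(s')-\phi_2(s)\big)-\int_d^t\mathcal K'(r)\psi'(r)\,dr,
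$$

where $\psi(r)=\int_{s-r}^{s'-r}(\phi_2(y)-\phi_2(s))\,dy$. Since $\|\psi(r)\|\le Hd\,r^{1/2}$, one more integration by parts bounds this by $CHd^{1/2}$. This proves the bound for $M(\partial_t)\phi$.

Finally, $\mathcal J$ does not increase the supremum or the Hölder seminorm of $\phi_2$. Also $\|\mathcal J\phi_1\|_{(t)}\lesssim\tau e^{-t/4}\int_0^tw\lesssim w(t)$, because $w(s)\le\tau^2w(t)$ for $s\le t$. ∎

## Appendix B. Proof of Lemma 3.7

We work in $J_-$. The construction in $J_+$ follows by reflection.

Take a smooth partition of unity $\{\chi_j\}$ on $\overline{J_-}$ with bounded overlap, whose supports are intervals of length comparable to $1/k$, and with $|\chi_j'|\lesssim|\xi|$. For $|\xi|\le1$ we take the single function $1$. Choose $\theta_j\in C_c^\infty(J_-)$ supported in $\operatorname{supp}\chi_j$, with $\int\theta_j=1$ and $\|\theta_j^{(i)}\|_1\lesssim k^i$ for $i\le2$. These choices can be made piecewise constant in $|\xi|$. Set

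$$
c_j=\int\chi_jd\,dx_3-\chi_j(0)m,\qquad d_0=\sum_jc_j\theta_j,\qquad\psi_h=-\frac{i\xi}{|\xi|^2}d_0,\qquad\psi_3=\int_{-\ell_-}^{x_3}(d-d_0).
$$

Then $\nabla\cdot\psi=d$, $\psi(-\ell_-)=0$ and $\psi(0)=me_3$.

Let $c=\sum_j|c_j|$. Clearly $c\lesssim|d|_0+|m|$. If $d=\nabla\cdot R$, then

$$
\int_{-\ell_-}^{x_3}\chi_jd=\chi_jR_3+\int_{-\ell_-}^{x_3}(\chi_j\,i\xi\cdot R_h-\chi_j'R_3).\tag{B.1}
$$

Taking $x_3=0$ gives $c\lesssim|\xi||R|_0+|m-R_3(0)|$.

The horizontal part satisfies $k^2|\psi_h|_0+|\psi_h|_2\lesssim k^2c/|\xi|$. The vertical part is the sum of the functions $\int_{-\ell_-}^{x_3}(\chi_jd-c_j\theta_j)$, and the $j$-th one is supported in $\operatorname{supp}\chi_j$. Estimating these functions directly, and then by (B.1), we get

$$
k|\psi_3|_0\lesssim|d|_0+c,\qquad|\psi_3|_0\lesssim|R|_0+c/k .
$$

Since $\psi_3'=d-d_0$, we also have $|\psi_3|_2\lesssim|d|_1+kc$. Altogether,

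$$
|\psi|_0\lesssim|R|_0+c/|\xi|,\qquad|\psi|_2\lesssim|d|_1+k^2c/|\xi| .
$$

The two bounds for $c$ complete the proof. ∎

## References

[1] H. Abidi, P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, *Comm. Pure Appl. Math.* 70 (2017).

[2] J. T. Beale, The initial value problem for the Navier–Stokes equations with a free surface, *Comm. Pure Appl. Math.* 34 (1981).

[3] M. E. Bogovskii, Solution of the first boundary value problem for the equation of continuity of an incompressible medium, *Soviet Math. Dokl.* 20 (1979).

[4] Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009.

[5] Y. Cai, B. Han, N. Zhao, Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field, arXiv:2606.29160.

[6] S. Chandrasekhar, *Hydrodynamic and Hydromagnetic Stability*, Clarendon Press, 1961.

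[7] A.-L. Dalibard, J. Guillod, A. Leblond, Long-time behavior of the Stokes-transport system in a channel, *Anal. PDE* 18 (2025).

[8] J. P. Goedbloed, S. Poedts, *Principles of Magnetohydrodynamics*, Cambridge University Press, 2004.

[9] Y. Guo, W. A. Strauss, Instability of periodic BGK equilibria, *Comm. Pure Appl. Math.* 48 (1995).

[10] Y. Guo, I. Tice, Linear Rayleigh–Taylor instability for viscous, compressible fluids, *SIAM J. Math. Anal.* 42 (2010).

[11] Y. Guo, I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, *Arch. Ration. Mech. Anal.* 207 (2013).

[12] Y. Guo, I. Tice, Decay of viscous surface waves without surface tension in horizontally infinite domains, *Anal. PDE* 6 (2013).

[13] F. Jiang, S. Jiang, On magnetic inhibition theory in non-resistive magnetohydrodynamic fluids, *Arch. Ration. Mech. Anal.* 233 (2019).

[14] F. Jiang, S. Jiang, Y. Wang, On the Rayleigh–Taylor instability for incompressible viscous magnetohydrodynamic equations, *Comm. Partial Differential Equations* 39 (2014).

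[15] F. Jiang, S. Jiang, Y. Zhao, On inhibition of Rayleigh–Taylor instability by a horizontal magnetic field in non-resistive MHD fluids: the viscous case, arXiv:2202.13731.

[16] M. Kruskal, M. Schwarzschild, Some instabilities of a completely ionized plasma, *Proc. Roy. Soc. London A* 223 (1954).

[17] F. Lin, L. Xu, P. Zhang, Global small solutions of 2-D incompressible MHD system, *J. Differential Equations* 259 (2015).

[18] A. Lunardi, *Analytic Semigroups and Optimal Regularity in Parabolic Problems*, Birkhäuser, 1995.

[19] F. Meyer, Untersuchung der Stabilität eines gravitierenden Plasmas in gekreuzten Magnetfeldern, *Z. Naturforsch.* 13a (1958).

[20] X. Ren, Z. Xiang, Z. Zhang, Global well-posedness for the 2D MHD equations without magnetic diffusion in a strip domain, *Nonlinearity* 29 (2016).

[21] Z. Tan, Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, *SIAM J. Math. Anal.* 50 (2018).

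[22] Y. Wang, Critical magnetic number in the MHD Rayleigh–Taylor instability, *J. Math. Phys.* 53 (2012).

[23] Y. Wang, Sharp nonlinear stability criterion of viscous non-resistive MHD internal waves in 3D, *Arch. Ration. Mech. Anal.* 231 (2019).

[24] Y. Wang, Z. Xin, Global well-posedness of free interface problems for the incompressible inviscid resistive MHD, *Comm. Math. Phys.* 388 (2021).
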